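\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\PP{{\textbf P}}
\def\HH{{\textbf H}}
\def\OO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\ee{\mathbf{e}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Moduli of theta-characteristics on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A \emph{theta-characteristic} on a complex principally polarized abelian variety $A$ of dimension $g$ is a symmetric line bundle representing the polarization. Equivalently, it is a quadratic form $q:A[2]\to \ZZ/2\ZZ$ whose polar form is the Weil pairing. It is \emph{even} or \emph{odd} according to the Arf invariant of $q$. The pairs $[A,q]$ form two irreducible moduli spaces $\cA_g^+$ and $\cA_g^-$, of degree $2^{g-1}(2^g\pm 1)$ over $\cA_g$. The first is the quotient of the Siegel space by the theta group $\Gamma_g(1,2)$, and is thus the natural domain of Riemann's theta constant.

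The aim of this paper is the birational classification of these spaces. In the even case we determine the Kodaira dimension for every $g$.

\begin{theorem}\label{even}
The moduli space $\cA_g^+$ is of general type for $g\geq 5$ and uniruled for $g\leq 4$.
\end{theorem}

In the odd case the transition takes place one step later.

\begin{theorem}\label{odd}
The moduli space $\cA_g^-$ is unirational if and only if $g\leq 5$.
\end{theorem}

In particular, of the two covers of $\cA_5$, the one of degree $496$ is unirational and the one of degree $528$ is of general type.

Let us place these statements among the known ones. The space $\cA_g$ is unirational for $g\leq 5$, see \cite{Cl}, \cite{D}, \cite{V}. It is of general type for $g\geq 7$, by work of Freitag, Tai \cite{T} and Mumford \cite{M3}, and then so are all its finite covers. Dittmann, Salvati Manni and Scheithauer \cite{DSS} proved that $\kappa(\cA_6)\geq 0$, and the Kodaira dimension of $\cA_6$ is the subject of the recent preprint \cite{W}. The space $\cA_g(2)$ of full level $2$ structures, which dominates both $\cA_g^+$ and $\cA_g^-$, is rational for $g\leq 3$ and of general type for $g\geq 4$, see \cite{DO}, \cite{HS}. This leaves the dimensions $g=4,5,6$. To our knowledge, the Kodaira dimension of $\cA_4^{\pm}$ and $\cA_5^{\pm}$ was unknown, and for $\cA_6^{\pm}$ one had only the lower bound inherited from $\cA_6$. For theta-characteristics on curves the corresponding problem is solved in \cite{F}, \cite{FV1}, \cite{FV2}.

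The space $\cA_6^-$ has a special feature. An odd theta function has a Taylor expansion $\theta=l+c+\cdots$, with $l$ linear and $c$ cubic. When $g=6$, the equations $l=c=0$ define a cubic threefold. Its invariants turn out to have precisely the weight and the vanishing at infinity required of pluricanonical forms.

\begin{theorem}\label{cubic}
The assignment $\theta\mapsto \{l=c=0\}$ is a dominant rational map from $\cA_6^-$ to the moduli space of cubic threefolds. Each invariant of degree $5n$ of cubic threefolds gives a regular $n$-canonical form on every smooth projective model of $\cA_6^-$. In particular, $\kappa(\cA_6^-)\geq 10$.
\end{theorem}

We do not determine the exact value of $\kappa(\cA_6^-)$. It is the only Kodaira dimension among those of the spaces $\cA_g^{\pm}$ that remains open.

We now outline the proofs and indicate their antecedents. Farkas and Verra \cite{FV1}, \cite{FV2} produce rational curves in spin moduli spaces by moving a curve on a $K3$ surface in a pencil whose base locus contains the support of an odd theta-characteristic. We need to carry along two theta-characteristics at once, since their difference is to define a Prym variety. In Section 1 this is done on a del Pezzo surface. In Section 2, which treats $\cA_4^+$, the pencil is replaced by a quadratic family of the kind familiar from the classical theory of contact curves.

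The proof that $\cA_5^+$ is of general type combines the theta constant with the Andreotti--Mayer divisor, whose class was computed in \cite{M3}. A combination of the same shape is used for spin curves in \cite{F}. The modular forms appearing in Theorem \ref{cubic} were introduced by McCrory, Shifrin and Varley \cite{MSV} in connection with the Schottky problem. Both arguments require an extension criterion for pluricanonical forms which takes into account the widths of the cusps. This variant of Tai's criterion \cite{T} is stated in Section 3 and proved in Section 5.

\section{Prym varieties of curves on del Pezzo surfaces}

We begin with some facts from \cite{M1} and \cite{M2}. A theta-characteristic $\vartheta$ on a smooth curve $C$ defines the quadratic form
$$q_{\vartheta}(\mu):=h^0(C,\vartheta\otimes \mu)+h^0(C,\vartheta) \bmod 2$$
on $JC[2]$. Its polar form is the Weil pairing and its Arf invariant is $h^0(C,\vartheta)\bmod 2$. Every quadratic form with this polar form comes from a unique $\vartheta$.

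Let $\cR_{g+1}$ be the irreducible moduli space of pairs $[C,\eta]$, where $C$ has genus $g+1$ and $0\neq \eta\in JC[2]$. If $P$ is the Prym variety of $[C,\eta]$, there is a canonical symplectic isomorphism $P[2]\cong \eta^{\perp}/\langle \eta\rangle$. The Prym map $\cR_{g+1}\to \cA_g$ is dominant for $g\leq 5$, see \cite{B}.

Suppose that $\vartheta_1\neq \vartheta_2$ are odd theta-characteristics on $C$ and set $\eta:=\vartheta_2\otimes\vartheta_1^{\vee}$. Then $q_{\vartheta_1}(\eta)=0$, so $q_{\vartheta_1}$ descends to $\eta^{\perp}/\langle\eta\rangle$. A symplectic plane containing $\eta$ has Arf invariant zero, hence the descended form is again odd. Thus $(C,\vartheta_1,\vartheta_2)$ determines a point of $\cA_g^-$.

For the rest of this section $g\in\{4,5\}$, and $S\subset \PP^g$ denotes a smooth anticanonical del Pezzo surface of degree $g$. These surfaces have finite automorphism groups and depend on $10-2g$ moduli. A smooth member of $|\OO_S(2)|=\PP^{3g}$ is a canonical curve of genus $g+1$. The pairs $(S,C)$ with $C\in|\OO_S(2)|$ therefore form an irreducible moduli space of dimension $10+g$. It is classical that this space dominates $\cM_{g+1}$.

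We first look at reducible quadratic sections. Given two $g$-pointed curves $E_1,E_2$ of genus $1$, let $X=E_1\cup E_2$ be the stable curve of genus $g+1$ obtained by identifying corresponding marked points.

\begin{lemma}\label{dp}
For a general point of $\cM_{1,g}\times \cM_{1,g}$, the canonical model of $X$ is the union of two hyperplane sections of a smooth del Pezzo surface $S\subset\PP^g$. If $g=5$, then $S$ is unique. If $g=4$, one can take for $S$ the base locus of a general pencil of quadrics containing $X$.
\end{lemma}
\begin{proof}
Consider the triples $(S,E_1,E_2)$, where $E_1,E_2$ are smooth transversal hyperplane sections of $S$, together with an ordering of $E_1\cap E_2$. They depend on $(10-2g)+2g=10$ moduli, and $X=E_1\cup E_2\subset\PP^g$ is canonically embedded. It suffices to show that the fibres of the map to $\cM_{1,g}\times\cM_{1,g}$ have dimension at most $10-2g$, and that $S$ is unique when $g=5$.

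If $g=4$, then $X$ is the base locus of a net of quadrics and $S$ corresponds to a pencil in this net. This gives the bound. The last assertion follows because smoothness of $S$ is an open condition on the pencil.

If $g=5$, write $I_X=I_S+(Q_0)$, and let $S'\supset X$ be another smooth quintic del Pezzo surface. The ideal of $S'$ is generated by the five independent Pfaffians $P_j$ of a skew-symmetric matrix $(a_{ij})$ of linear forms, and $\sum_j a_{ij}P_j=0$. We have $P_j\equiv c_jQ_0 \bmod I_S$ with $c_j\in \CC$. Since $I_S$ is prime and contains no linear forms, $\sum_j a_{ij}c_j=0$ for every $i$. If some $c_j$ were non-zero, then after a change of basis the matrix would have a zero column, and four of its Pfaffians would vanish. Hence all $c_j$ are zero and $S'=S$.
\end{proof}

\begin{lemma}\label{cover}
There is a rational variety $\cU$, dominating $\cM_{1,g}\times\cM_{1,g}$, which parametrizes a family of curves $X=E_1\cup E_2$ as above, together with line bundles $\alpha$ such that $\alpha^{\otimes 2}\cong \OO_X$ and $\alpha_{|E_1}$, $\alpha_{|E_2}$ are non-trivial.
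\end{lemma}
\begin{proof}
Fix three non-collinear points $o,o',r\in\PP^2$. The cubics passing through $r$, tangent to $\overline{or}$ at $o$ and tangent to $\overline{o'r}$ at $o'$ form a $\PP^4$. On a smooth member $\tilde E$ the class $o'-o$ has order two. Every elliptic curve $(\tilde E,o)$ with a point $o'$ of order two occurs in this system, as one sees by embedding it with $|2o+r|$ for a general $r\in\tilde E$.

Let $\cU_0$ be the irreducible variety of tuples $(\tilde E,x_2,\ldots,x_g)$, with $\tilde E$ a smooth member and $x_j\in \tilde E$. Since $g-1\leq 4$, it is birational to a projective bundle over $(\PP^2)^{g-1}$, so it is rational. Set $x_1:=o$ and let $\iota$ be the translation by $o'-o$. Marking the images of the $x_j$ on $E:=\tilde E/\iota$ gives a dominant map $\cU_0\dashrightarrow \cM_{1,g}$.

Given two general points of $\cU_0$, we glue $\tilde E_1$ to $\tilde E_2$ by identifying the corresponding points $x_j$, and also the corresponding points $\iota(x_j)$. The result is an \'etale double cover of $X$ which is connected over each component. We let $\alpha$ be the anti-invariant part of the direct image of its structure sheaf, and $\cU$ a suitable open subset of $\cU_0\times\cU_0$.
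\end{proof}

The next statement passes from $X$ to a smooth curve.

\begin{proposition}\label{two}
Let $X=E_1\cup E_2\subset S$ and $\alpha$ be as above. Choose a general section $s\in H^0(X,\alpha(1))$, and then a general $Q\in H^0(S,\OO_S(2))$ with $Q_{|X}=s^2$. The curve $C:=\{Q=0\}$ is smooth and $C\cdot E_i=2Z_i$. The line bundles $\vartheta_i:=\OO_C(Z_i)$ are distinct theta-characteristics with $h^0(C,\vartheta_i)=1$. For fixed $(S,X,\alpha)$, these curves form a $g$-dimensional family in $|\OO_S(2)|$.
\end{proposition}
\begin{proof}
Since $\OO_X(1)=\omega_X$ and $H^0(X,\alpha)=0$, we have $h^0(X,\alpha(1))=g$. The restriction map to $H^0(E_1,\alpha(1))$ has kernel $H^0(E_2,\alpha)=0$, hence it is an isomorphism. The same holds for $E_2$. A general $s$ therefore vanishes on $E_i$ along a reduced divisor $Z_i$ of degree $g$ which avoids the nodes of $X$.

As $H^1(S,\OO_S)=0$, the lifts $Q$ of $s^2$ form an affine line. Together with $X$ they make up a pencil whose base locus is supported on $Z_1\cup Z_2$. The member $X$ is smooth at these points, so the general member $C$ is smooth by Bertini's theorem. By construction $C\cdot E_i=2Z_i$, whence $\vartheta_i^{\otimes 2}=K_C$. Moreover
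$$h^0(C,\vartheta_i)=h^0(C,K_C(-Z_i))=h^0(S,\mathcal I_{Z_i}(1))=1+h^0(E_i,\alpha)=1.$$
Since $Z_1\neq Z_2$, it follows that $\vartheta_1\neq\vartheta_2$. Finally, the sections $Q$ depend on $g+1$ parameters, because $Q$ determines $s$ up to sign.
\end{proof}

\begin{theorem}\label{unirational}
The moduli spaces $\cA_4^-$ and $\cA_5^-$ are unirational.
\end{theorem}
\begin{proof}
Let $\cW$ parametrize a general point of $\cU$, a surface $S$ as in Lemma \ref{dp}, and a pair $(s,Q)$ as in Proposition \ref{two}. Over the function field of $\cU$, the surface $S$ is either unique, and hence defined over that field, or is given by a point of the dual plane of $\PP H^0(\mathcal I_X(2))$. Next $s$ varies in a vector space and $Q$ in an affine line. Therefore $\cW$ is rational.

By Lemmas \ref{dp} and \ref{cover}, the triples $(S,E_1,E_2)$ occurring in $\cW$ depend on $10$ moduli. The quadruples $(S,E_1,E_2,C)$ then depend on $10+g$ moduli. Given $(S,C)$, there are only finitely many possibilities for $E_i$, since its hyperplane is determined by $\vartheta_i$. Hence $\cW$ dominates the moduli space of pairs $(S,C)$, and consequently $\cM_{g+1}$.

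It follows that the map $\cW\to\cR_{g+1}$ given by $[C,\vartheta_2\otimes\vartheta_1^{\vee}]$ is dominant, and so is its composition with the Prym map. We have seen that this composition lifts to $\cA_g^-$. The lift is dominant, because $\cA_g^-$ is irreducible and finite over $\cA_g$.
\end{proof}

\section{A family of rational curves sweeping $\cA_4^+$}

For even characteristics we use ramified covers. Let $\cR_{4,2}$ be the irreducible $11$-dimensional moduli space of triples $[C,x+y,\eta]$, where $C$ has genus $4$, the points $x,y$ are distinct, and $\eta^{\otimes 2}=\OO_C(x+y)$. The Prym variety $P$ of the associated double cover is principally polarized of dimension $4$, and pull-back induces a symplectic isomorphism $JC[2]\cong P[2]$, see \cite{M2}. Even theta-characteristics on $P$ thus correspond bijectively to those on $C$. The codifferential of the Prym map $\cR_{4,2}\to\cA_4$ is the multiplication map
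\begin{equation}\label{codiff}
\Sym^2H^0(C,K_C\otimes\eta)\longrightarrow H^0\bigl(C,K_C^{\otimes 2}(x+y)\bigr),
\end{equation}
see \cite{LO}. A general $C$ is a curve $\{F=0\}$ of bidegree $(3,3)$ on $Y:=\PP^1\times\PP^1$. Its two trigonal pencils are $A_1:=\OO_C(1,0)$ and $A_2:=\OO_C(0,1)$. Since $h^0(A_i^{\otimes 2})=3$, each divisor in $|A_i^{\otimes 2}|$ is a sum of two members of $|A_i|$.

\begin{lemma}\label{general4}
For a general point of $\cR_{4,2}$, the map \eqref{codiff} is injective and $|K_C\otimes\eta^{\vee}|$ is a base point free pencil.
\end{lemma}
\begin{proof}
A non-zero element in the kernel of \eqref{codiff} is a quadric of rank $3$ or $4$. It yields a decomposition $K_C\otimes\eta=M_1\otimes M_2$ with $h^0(M_j)\geq 2$. The total degree being $7$, we may assume that $M_1=A_i$. By Riemann--Roch, $A_i\otimes\eta^{\vee}=\OO_C(a+b)$ for some $a,b\in C$. Then $2a+2b+x+y$ is a sum of two members of $|A_i|$, which are distinct because $x\neq y$. So $a$ and $b$ are ramification points of $A_i$. For each $C$ this leaves finitely many $\eta$, which proves the first claim.

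Since $C$ is not hyperelliptic, $\eta$ is not effective and $h^0(K_C\otimes\eta^{\vee})=2$. If $c$ is a base point, then $\eta=\OO_C(a+b-c)$ with $c\neq a,b$. Thus $x+y+2c$ and $2a+2b$ are distinct linearly equivalent divisors. If they are disjoint, they are ramified fibres of a map $C\to\PP^1$ of degree $4$. This map has total ramification $14$ and at most $13$ branch points, so such triples depend on at most $10$ moduli. Otherwise we may assume that $x=a$. Then $y+2c$ and $x+2b$ are ramified members of some $|A_i|$, which leaves finitely many $x+y$ for each $C$.
\end{proof}

In particular the Prym map is dominant, and at a general point its differential has a $1$-dimensional kernel.

\begin{theorem}\label{four}
The moduli space $\cA_4^+$ is uniruled.
\end{theorem}
\begin{proof}
A general point of $\cA_4^+$ is given by a general $[C,x+y,\eta]\in\cR_{4,2}$ and an even theta-characteristic $\vartheta$ on $C$. As $C$ is general, $H^0(C,\vartheta)=0$. Let $u$ be a section of $\eta^{\otimes 2}$ with divisor $x+y$, and set
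$$L_1:=\vartheta\otimes A_1,\qquad L_2:=\vartheta\otimes\eta^{\vee}\otimes A_2,\qquad L_3:=K_C\otimes\eta^{\vee}.$$
We look for non-zero sections $\sigma_i\in H^0(C,L_i)$ and forms $F_1,F_2,F_3$ on $Y$, of bidegrees $(3,1)$, $(1,3)$, $(2,2)$, such that
$$F_{1|C}=\sigma_1^2,\qquad F_{2|C}=\sigma_2^2u,\qquad F_{3|C}=\sigma_3^2u.$$

The form $F_3$ exists for every $\sigma_3$. The forms of bidegree $(1,3)$ restrict to a hyperplane in $H^0(\OO_C(1,3))$, so the existence of $F_2$ is one quadratic condition on $\sigma_2$. Since $h^0(L_2)\geq 2$, it has a non-zero solution, which we fix.

To treat $F_1$, let $\pi:C\to\PP^1$ be the map given by $A_1$. The bundle $\pi_*\vartheta$ has no cohomology, so $\pi_*L_1=\OO_{\PP^1}^{\oplus 3}$. In particular $|L_1|$ is a base point free net. As $L_1^{\otimes 2}=\omega_{\pi}$, relative duality shows that $\sigma\mapsto \mathrm{Tr}_{\pi}(\sigma^2)$ is a non-degenerate quadratic form on $H^0(L_1)$. The forms of bidegree $(3,1)$ are the sections of $\omega_{Y/\PP^1}(C)$. They restrict to a hyperplane in $H^0(\omega_{\pi})$, which by the residue theorem is the kernel of the trace. Hence the admissible $\sigma_1$ form a smooth conic in $|L_1|$.

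We choose $\sigma_1$ general on this conic and $\sigma_3$ general. By Lemma \ref{general4}, the three sections $\sigma_1$, $\sigma_2u$ and $\sigma_3$ have pairwise disjoint zero loci. The product $\sigma_1\sigma_2\sigma_3u$ is a section of $K_C^{\otimes 3}$, so it lifts to a form $G$ of bidegree $(3,3)$. Then $G^2-F_1F_2F_3=FF'$ for some $F'$ of bidegree $(3,3)$. We define
$$C_t:=\{F+2tG+t^2F'=0\}\subset Y.$$
The identity
$$F\cdot(F+2tG+t^2F')=(F+tG)^2-t^2F_1F_2F_3$$
shows that $F_1F_2F_3$ is a square on $C_t$. For small $t$ the curve $C_t$ is smooth, and the disjointness of the zero loci implies that
$$\mathrm{div}(F_{1|C_t})=2Z_t,\qquad \mathrm{div}(F_{3|C_t})=2D_t+x_t+y_t,$$
where $x_t,y_t$ are simple zeros close to $x,y$. We set
$$\vartheta_t:=\OO_{C_t}(Z_t)\otimes \OO_Y(-1,0),\qquad \eta_t:=K_{C_t}(-D_t).$$
Then $\eta_t^{\otimes 2}=\OO_{C_t}(x_t+y_t)$, and $\vartheta_t$ is a theta-characteristic, which is even because it deforms $\vartheta$. The divisor $x_t+y_t$ is the set of zeros of odd multiplicity of $F_3$. So all these data depend rationally on $t$, and we obtain a rational map $\PP^1\dashrightarrow\cA_4^+$ sending $0$ to the given point.

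It remains to show that this map is non-constant for some choice of $(\sigma_1,\sigma_3)$. Since $G$ vanishes at $x$ and $y$, the points $x_t,y_t\in Y$ are constant to first order. The tangent vector to our family in $\cR_{4,2}$ is therefore, up to a scalar, the image of $G_{|C}$ under the coboundary map
$$H^0\bigl(N_{C/Y}(-x-y)\bigr)\longrightarrow H^1\bigl(T_C(-x-y)\bigr).$$
The kernel of this map is $\bigoplus_{i=1}^2 H^0(A_i^{\otimes 2}(-x-y))$, which has dimension $2$. As $\sigma_1$ and $\sigma_3$ vary, the sections $G_{|C}$ span $\sigma_2u\cdot H^0(L_1)\cdot H^0(L_3)$. This space has dimension at least $3+2-1=4$. The tangent vectors thus span a space of dimension at least $2$, and one of them lies outside the kernel of the differential of the Prym map.
\end{proof}

\section{The theta constant and the Kodaira dimension of $\cA_g^+$}

We turn to modular forms, for which we refer to \cite{I}. Let $\HH_g$ be the Siegel space, $\Gamma_g:=Sp_{2g}(\ZZ)$ and $\ee(x):=\exp(2\pi i x)$. For a symmetric matrix $B$ we write $B[v]:={}^tvBv$. If $B$ is integral, $t_B\in\Gamma_g$ denotes the translation $\tau\mapsto\tau+B$. To a characteristic $m=(\epsilon,\delta)$ with $\epsilon,\delta\in\{0,1\}^g$ one attaches the function
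$$\theta_m(\tau,z):=\sum_{v\in\ZZ^g+\epsilon/2}\ee\Bigl(\tfrac12\tau[v]+{}^tv\bigl(z+\tfrac{\delta}{2}\bigr)\Bigr).$$
The group $\Gamma_g$ permutes the characteristics, with two orbits distinguished by parity. If $j=j(\gamma,\tau)\in GL_g(\CC)$ is the usual automorphy factor of $\gamma\in\Gamma_g$, then
\begin{equation}\label{transf}
\theta_{\gamma m}\bigl(\gamma\tau,{}^tj^{-1}z\bigr)=\zeta\,\det(j)^{1/2}\,\ee\bigl(Q(z)\bigr)\,\theta_m(\tau,z),
\end{equation}
where $\zeta^8=1$ and $Q$ is a quadratic form in $z$. Denoting by $\Gamma_m$ the stabilizer of $m$, we have $\cA_g^{\pm}=\Gamma_m\backslash\HH_g$, according to the parity of $m$. From the series one reads off that
\begin{equation}\label{char}
t_B\in\Gamma_m\ \Longleftrightarrow\ B\epsilon\equiv \mathrm{diag}(B) \bmod 2.
\end{equation}

For a Fourier series $f=\sum_T a(T)\,\ee(\tr(T\tau))$ and a positive semidefinite matrix $B$, we set
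$$\ord_B(f):=\inf\{\tr(TB):a(T)\neq 0\}.$$
We also write $d\tau:=\bigwedge_{i\leq j}d\tau_{ij}$. The following criterion will be proved in Section 5.

\begin{proposition}\label{extension}
Let $g\geq 5$, let $\Gamma\subset\Gamma_g$ be a subgroup of finite index containing $-1$, and let $f$ be a modular form of weight $n(g+1)$ for $\Gamma$. Assume that
$$\ord_B(f|\gamma)\geq n$$
for all $\gamma\in\Gamma_g$ and all non-zero positive semidefinite integral $B$ with $t_B\in\gamma^{-1}\Gamma\gamma$. Then $f\cdot(d\tau)^{\otimes n}$ is a regular $n$-canonical form on every smooth projective model of $\Gamma\backslash\HH_g$.
\end{proposition}

A modular form $N=\sum a(T)\,\ee(\tr(T\tau))$ for $\Gamma_g$ vanishes to order at least $b$ along the boundary divisor $D$ of the partial compactification of $\cA_g$ precisely when
\begin{equation}\label{order}
a(T)\neq 0\ \Longrightarrow\ T[v]\geq b\ \mbox{ for all }0\neq v\in\ZZ^g.
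\end{equation}
Mumford \cite{M3} computed the class of the effective divisor $N_0'$, which is the part of the Andreotti--Mayer divisor residual to the theta-null divisor. It equals $108\lambda-14D$ for $g=5$ and $1100\lambda-146D$ for $g=6$. Passing to a multiple, we obtain in both cases a non-zero modular form $N$ of weight $k$ which satisfies \eqref{order}, where
\begin{equation}\label{slope}
k<(2g-2)\,b.
\end{equation}
Indeed, $108/14<8$ and $1100/146<10$.

\begin{lemma}\label{twice}
Let $g\in\{5,6\}$, let $m$ be even, and let $B\neq 0$ be a positive semidefinite integral matrix with $t_B\in\Gamma_m$. Then $\ord_B\bigl(\theta_m(\tau,0)^{8b}N\bigr)\geq 2b$.
\end{lemma}
\begin{proof}
Let $r$ be the rank of $B$, and let $T$ satisfy the inequalities in \eqref{order}. If $r\geq 2$, we claim that $\tr(TB)\geq 2b$. After an integral change of basis, $B$ is a positive definite $r\times r$ block bordered by zeros. We replace $B$ and $T$ by their $r\times r$ blocks. For $3\leq r\leq 6$, the inequality of the means and Hermite's inequality give
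$$\tr(TB)\geq r\,(\det T\det B)^{1/r}\geq r\,(3/4)^{(r-1)/2}\,b\geq 2b.$$
For $r=2$ we may assume that $0\leq 2B_{12}\leq B_{11}\leq B_{22}$, and then
$$\tr(TB)=(B_{11}-B_{12})T[e_1]+(B_{22}-B_{12})T[e_2]+B_{12}T[e_1+e_2]\geq 2b.$$

If $r=1$, then $B=\ell\, w\,{}^tw$ with $w\in\ZZ^g$ primitive and $\ell\geq 1$, so that $\ord_B(N)\geq \ell b$. Only the case $\ell=1$ is left. There \eqref{char} says that ${}^tw\epsilon$ is odd. Hence $\frac12B[v]\geq\frac18$ for all $v\in\ZZ^g+\epsilon/2$, and the factor $\theta_m(\tau,0)^{8b}$ supplies the missing $b$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{even}.}
For $g\leq 3$ the space $\cA_g^+$ is dominated by the rational variety $\cA_g(2)$, and $g=4$ is Theorem \ref{four}. For $g\geq 7$ it is finite over a variety of general type.

Let $g\in\{5,6\}$ and let $m$ be even. By \eqref{transf}, the function $G_m:=\theta_m(\tau,0)^{8b}N$ is a non-zero modular form of weight $k+4b$ for $\Gamma_m$, and $G_m|\gamma=G_{\gamma^{-1}m}$. By \eqref{slope}, the integer
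$$d:=2b(g+1)-(k+4b)$$
is positive. For any modular form $h$ of weight $\nu d$ for $\Gamma_g$, the product $hG_m^{\nu}$ has weight $2b\nu(g+1)$. By Lemma \ref{twice} it satisfies the hypothesis of Proposition \ref{extension} with $n=2b\nu$. For even $\nu$, the dimension of the space of forms $h$ grows like $\nu^{g(g+1)/2}$. Therefore $\cA_g^+$ is of general type.
\hfill$\Box$

\section{Cubic threefolds and the canonical ring of $\cA_6^-$}

Let $R$ be the ring of $SL_5$-invariants of cubic forms in five variables. It is a graded domain of dimension $35-24=11$. The action of the centre of $SL_5$ shows that all degrees in $R$ are multiples of $5$. An element $I\in R_{5n}$ satisfies $I(c\circ A)=\det(A)^{3n}I(c)$ for $A\in GL_5$.

We recall the classical transfer of invariants to hyperplane sections. Given a linear form $l\neq 0$ and a cubic form $c$ on $\CC^6$, choose $A\in SL_6$ with $l\circ A=z_6$, and set
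$$J(l,c):=I\bigl((c\circ A)_{|z_6=0}\bigr).$$
This is independent of $A$. It is regular for $l\neq 0$, hence a polynomial. It has degree $3n$ in $l$ and $5n$ in $c$, depends only on the class of $c$ modulo $l$, and satisfies
\begin{equation}\label{weight}
J(l\circ A,c\circ A)=\det(A)^{3n}J(l,c)\quad\mbox{for all }A\in GL_6.
\end{equation}

For an odd characteristic $m$ we write $\theta_m(\tau,z)=l_{\tau}(z)+c_{\tau}(z)+\cdots$ and, as in \cite{MSV}, consider the function
$$f_{I,m}(\tau):=J(l_{\tau},c_{\tau}).$$
The factor $\ee(Q(z))$ in \eqref{transf} changes $c_{\tau}$ by a multiple of $l_{\tau}$, and $J$ has total degree $8n$. Hence $f_{I,m}$ is a modular form for $\Gamma_m$ of weight $4n+3n=7n$, with trivial character, and $f_{I,m}|\gamma=f_{I,\gamma^{-1}m}$. This is the weight of an $n$-canonical form.

\begin{proposition}\label{vanishing}
If $B\neq 0$ is positive semidefinite and $t_B\in\Gamma_m$, then $\ord_B(f_{I,m})\geq n$.
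\end{proposition}
\begin{proof}
Set $\Lambda:=\ZZ^6+\epsilon/2$. Suppose first that $\Lambda\cap\mathrm{Ker}(B)=\emptyset$. Then $\frac12B[v]=\frac18B[2v]\geq\frac18$ for all $v\in\Lambda$. So every coefficient of $l_{\tau}$ and of $c_{\tau}$ has order at least $\frac18$. Since $J$ has degree $8n$, the claim follows.

Suppose now that there exists $v_0\in\Lambda\cap\mathrm{Ker}(B)$. Then $B\epsilon\equiv 0 \bmod 2$, so by \eqref{char} the diagonal of $B$ is even. It follows that $\frac12B[v]=\frac12B[v-v_0]$ is an integer for all $v\in\Lambda$, and it is positive unless $v\in\mathrm{Ker}(B)$.

Using the $SL_6$-invariance of $J$, choose dual coordinates $z_i$ and $v_i$ such that $v_1$ vanishes on $\mathrm{Ker}(B)$. The Taylor coefficient of a monomial divisible by $z_1$ involves only those $v$ with $v_1\neq 0$, so it has order at least $1$. By \eqref{weight}, every monomial of $J$ has total weight $3n$ with respect to $z_1$. Each of its factors has weight at most $3$, so at least $n$ factors have order at least $1$.
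\end{proof}

\begin{proposition}\label{injective}
If $I\neq 0$, then $f_{I,m}\neq 0$.
\end{proposition}
\begin{proof}
We may take $\epsilon=\delta=(1,0,\ldots,0)$. Assume that $f_{I,m}=0$. We degenerate the theta function in two steps.

Write the variables as $(w,z)\in\CC\times\CC^5$ and the period matrix as
$\left(\begin{smallmatrix}\tau_0&2\,{}^t\beta\\ 2\beta&\tau\end{smallmatrix}\right)$, with $\tau\in\HH_5$ and $\beta\in\CC^5$. Let $\theta(z):=\theta_0(\tau,z)$, and assume that $\theta(\beta)\neq 0$. Denote by $\psi_+$ and $\psi_-$ the even and odd parts of $\psi(z):=\log\theta(\beta+z)$, and by $\psi_k$ its term of degree $k$. As $\mathrm{Im}\,\tau_0\to\infty$, the function $\ee(-\tau_0/8)\theta_m$ tends to
$$i\bigl(\ee(w/2)\,\theta(\beta+z)-\ee(-w/2)\,\theta(\beta-z)\bigr)=2i\exp(\psi_+)\sinh(\pi iw+\psi_-).$$
Up to a common non-zero factor, the linear term of this limit is $\pi iw+\psi_1$, and its cubic term is congruent to $\psi_3$ modulo the linear one. Therefore $I(\psi_3)=0$.

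Next let all $\mathrm{Im}\,\tau_{ii}$ tend to infinity, keeping fixed the values $\ee(\beta_i+\tau_{ii}/2)=t$ and $\ee(\tau_{ij})=1+u_{ij}$ for $i\neq j$. After rescaling $z$, the function $\theta(\beta+z)$ tends to
$$P:=\sum_{U\subset\{1,\ldots,5\}}\ \prod_{i\in U}X_i\prod_{\{i,j\}\subset U}(1+u_{ij}),\qquad X_i:=t\exp(z_i).$$
For distinct $i,j,k$, the coefficients of $X_i$, $X_iX_j$ and $X_iX_jX_k$ in $\log P$ are
$$1,\qquad u_{ij},\qquad s_{ijk}+u_{ij}u_{jk}u_{ik},$$
where $s_{ijk}:=u_{ij}u_{ik}+u_{ij}u_{jk}+u_{ik}u_{jk}$. Let $c_{t,u}$ be $6/t$ times the term of degree $3$ in $z$ of $\log P$. It is holomorphic in $t$ near $0$, and $I(c_{t,u})=0$. The coefficients of $z_i^3$, $z_i^2z_j$ and $z_iz_jz_k$ in $c_{t,u}$ are respectively
$$1+O(t),\qquad 3tu_{ij}+O(t^2),\qquad 6t^2(s_{ijk}+u_{ij}u_{jk}u_{ik})+O(t^3).$$

By the inverse function theorem, each cubic form close to $\sum z_i^3$ can be written uniquely as
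$$\sum_i y_i^3+6\sum_{i<j<k}\mu_{ijk}\,y_iy_jy_k,\qquad y=Az,$$
with $(A,\mu)\in GL_5\times\CC^{10}$ close to $(1,0)$. For $c_{t,u}$, comparison of first order terms gives $A_{ii}=1+O(t)$, $A_{ij}=tu_{ij}+O(t^2)$ for $i\neq j$, and $\mu=O(t^2)$. The coefficient of $z_iz_jz_k$ in $\sum y_i^3$ is then $6t^2s_{ijk}+O(t^3)$, so that
$$\mu_{ijk}=t^2\,u_{ij}u_{jk}u_{ik}+O(t^3).$$

At the point where all $u_{ij}=1$, the Jacobian matrix of the ten monomials $u_{ij}u_{jk}u_{ik}$ is the incidence matrix of edges and triangles in the complete graph on five vertices. If each triangle is labelled by the complementary edge, this is the adjacency matrix of the Petersen graph. Its eigenvalues are $3$, $1$ and $-2$, so it is invertible. Hence for small $t\neq 0$, the image of $u\mapsto\mu$ contains an open subset of $\CC^{10}$. Thus $I$ vanishes on an open set of cubic forms, and $I=0$.
\end{proof}

\noindent\emph{Proof of Theorems \ref{cubic} and \ref{odd}.}
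By Propositions \ref{extension} and \ref{vanishing}, the assignment $I\mapsto f_{I,m}\cdot(d\tau)^{\otimes n}$ is a graded homomorphism from $\bigoplus_n R_{5n}$ to the canonical ring of any smooth projective model of $\cA_6^-$. It is injective by Proposition \ref{injective}. Hence the map $\cA_6^-\dashrightarrow\mathrm{Proj}(R)$ is well defined and dominant, and $\kappa(\cA_6^-)\geq 10$. This proves Theorem \ref{cubic}.

In particular $\cA_6^-$ is not unirational, and neither is $\cA_g^-$ for $g\geq 7$, being of general type. For $g\leq 3$ the space $\cA_g^-$ is dominated by the rational variety $\cA_g(2)$, and the cases $g=4,5$ are Theorem \ref{unirational}.
\hfill$\Box$

\section{Extension of pluricanonical forms}

It remains to prove Proposition \ref{extension}. We examine one divisor at a time through its local monodromy, so that no toroidal compactification needs to be chosen. The numerical input is the following estimate, which goes back to \cite{T} and for which we give a short proof. We write $\{x\}$ for the fractional part of $x$.

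\begin{lemma}\label{age}
Let $g\geq 5$ and let $a_1,\ldots,a_g\in\mathbb Q/\ZZ$ be neither all $0$ nor all $\frac12$. Assume that the $2g$ numbers $\ee(\pm a_j)$ are the eigenvalues of an integral matrix. Then
$$\Sigma:=\sum_{i\leq j}\{a_i+a_j\}\geq 1.$$
\end{lemma}
\begin{proof}
The numbers $x_k:=\sum_j\cos(2\pi ka_j)$ lie in $\frac12\ZZ$. Adding $\frac12$ to all $a_j$ does not change $\Sigma$, so we may assume that $0\leq x_1<g$. If $x_2=g$, every $a_j$ is $0$ or $\frac12$ and both values occur, whence $\Sigma\geq (g-1)/2$. Assume from now on that $x_2\leq g-\frac12$.

Suppose that $x_1=g-\frac12$. The non-zero numbers among the $2-2\cos(2\pi a_j)$ are positive algebraic integers, permuted by the Galois group. Their sum is $1$ and their product is a positive integer. So there is only one of them, and it equals $1$. Thus one $a_j$ is $\pm\frac16$ and the others vanish, which gives $\Sigma\geq\frac13+\frac{g-1}{6}\geq 1$.

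Suppose finally that $x_1\leq g-1$. We have $\sin^2y\leq\frac34y$ for $y\geq 0$. Indeed, the maximum of $\sin^2(y)/y$ is attained at the root of $\tan y=2y$ in $(0,\frac{\pi}{2})$. This root exceeds $\frac98$, and the value there is $4y/(1+4y^2)<\frac34$. Hence $1-\cos(2\pi x)\leq\frac{3\pi}{2}\{x\}$ for all real $x$. Since
$$\sum_{i\leq j}\cos 2\pi(a_i+a_j)=\frac12\,\mathrm{Re}\Bigl(\bigl(\sum_j\ee(a_j)\bigr)^2+\sum_j\ee(2a_j)\Bigr)\leq\frac{x_1^2+x_2}{2},$$
we conclude that
$$\frac{3\pi}{2}\,\Sigma\geq\frac{g^2+g-x_1^2-x_2}{2}\geq g-\frac14>\frac{3\pi}{2}.\qedhere$$
\end{proof}

\noindent\emph{Proof of Proposition \ref{extension}.}
Let $E$ be a prime divisor on a smooth projective model of $\Gamma\backslash\HH_g$. It suffices to prove regularity at a general point of $E$. Choose there a polydisc with coordinates $(t,w)$, where $w=(w_2,\ldots,w_{g(g+1)/2})$ and $E=\{t=0\}$. We may assume that the complement of $E$ in this polydisc is an open subset of $\Gamma\backslash\HH_g$ over which $\HH_g$ is unramified. Writing $t=\ee(\xi)$, we obtain a holomorphic map $\tau(\xi,w)$ with values in $\HH_g$, and an element $M\in\Gamma$, unique up to sign, such that
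$$\tau(\xi+1,w)=M\cdot\tau(\xi,w).$$
A choice of sign defines a polarized variation of Hodge structure of weight one on $\{t\neq 0\}$, with monodromy $M$. By the monodromy theorem \cite{S}, there is an $e\geq 1$ with $(M^e-1)^2=0$. We distinguish two cases.

\vskip 3pt
\noindent{\bf (i)} \emph{One of $\pm M$ is unipotent.} We may assume that $(M-1)^2=0$. The image of $M-1$ is isotropic, so $M=\gamma t_B\gamma^{-1}$ for some $\gamma\in\Gamma_g$ and some integral symmetric $B$. We replace $\tau$ by $\gamma^{-1}\tau$ and $f$ by $f|\gamma$. For $v\in\ZZ^g$, the function $\ee(\tau[v])$ is single-valued, bounded and nowhere zero on $\{t\neq 0\}$. It is therefore $t^{B[v]}$ times a unit, with $B[v]\geq 0$. Thus $B$ is positive semidefinite and
\begin{equation}\label{orbit}
\tau=\xi B+\tau_0(t,w),
\end{equation}
with $\tau_0$ holomorphic across $t=0$.

For a real vector $0\neq v\in\mathrm{Ker}(B)$, the harmonic function $\mathrm{Im}\,\tau_0[v]$ is positive for $t\neq 0$, hence also for $t=0$. After shrinking the polydisc, we can therefore find $y_0$ such that $iy_0B+\tau_0$ takes values in a compact subset of $\HH_g$. The Fourier series of $f$ converges absolutely and uniformly there, and so
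\begin{equation}\label{bound}
f(\tau)=O\bigl(|t|^{\ord_B(f)}\bigr).
\end{equation}
If $B=0$, both $f(\tau)$ and $d\tau$ are regular. If $B\neq 0$, then $d\tau$ has at most a simple pole along $E$ by \eqref{orbit}, while $f(\tau)$ vanishes to order at least $n$ by hypothesis.

\vskip 3pt
\noindent{\bf (ii)} \emph{Neither of $\pm M$ is unipotent.} We make the base change $t=s^e$. The monodromy becomes unipotent, so \eqref{orbit} and \eqref{bound} hold in the coordinate $s$. Let $\mathbb V$ be the canonical extension across $s=0$ of the flat bundle, and $\mathbb E\subset\mathbb V$ the extended Hodge bundle, see \cite{S}. In the normal form \eqref{orbit}, the bundle $\mathbb E$ is framed by the normalized differentials $dz_1,\ldots,dz_g$. The Kodaira--Spencer map sends $dz_i\,dz_j$ to a constant multiple of $d\tau_{ij}$, so it extends to a morphism
$$\phi:\Sym^2\mathbb E\longrightarrow\Omega^1(\log\{s=0\}).$$
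The Fourier expansion of a modular form involves only positive semidefinite $T$. Hence, by \eqref{bound}, $f$ extends to a holomorphic section of
$$(\det\mathbb E)^{\otimes n(g+1)}=(\det\Sym^2\mathbb E)^{\otimes n}.$$
Up to a constant, $f\cdot(d\tau)^{\otimes n}$ is the image of this section under $(\det\phi)^{\otimes n}$.

The deck transformation $s\mapsto\ee(1/e)s$ acts on $\mathbb V$ and $\mathbb E$, and $\phi$ is equivariant. Choose a frame $\omega_1,\ldots,\omega_g$ of $\mathbb E$ consisting of eigensections, with eigenvalues $\ee(a_j)$. On the fibre of $\mathbb V$ over $s=0$, the deck transformation has the same eigenvalues as $M$. Since $\mathbb V/\mathbb E\cong\mathbb E^{\vee}$, these eigenvalues are the numbers $\ee(\pm a_j)$. Thus Lemma \ref{age} applies.

The frame $ds/s,\,dw_k$ of the target of $\phi$ is invariant. So the coefficients of $\phi(\omega_i\omega_j)$ are eigenfunctions with eigenvalue $\ee(a_i+a_j)$, and are divisible by $s^{e\{a_i+a_j\}}$. Therefore $\det\phi$ is divisible by $s^{e\Sigma}$, and
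$$f\cdot(d\tau)^{\otimes n}=h\cdot\Bigl(\frac{dt}{t}\wedge dw\Bigr)^{\otimes n},\qquad h=O\bigl(|t|^{n\Sigma}\bigr).$$
Since $\Sigma\geq 1$, this form is regular along $E$.
\hfill$\Box$

\end{document}
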